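# Compact endomorphisms do not detect the approximation property

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct closed subspaces of $c_0$ and of $\ell_p$, for every $2<p<\infty$, which fail the approximation property although every compact operator on them is a norm limit of finite rank operators. This answers Problem 1.e.9 of Lindenstrauss and Tzafriri in the negative. More generally, we show that a finite-dimensional algebra occurs as the quotient of the compact operators by the approximable operators on some Banach space if and only if it is nilpotent.

## 1. Introduction

The scalar field $\mathbb K$ is $\mathbb R$ or $\mathbb C$. We write $\mathcal L(X)$, $\mathcal K(X)$ and $\mathcal F(X)$ for the bounded, compact and finite rank operators on a Banach space $X$, and $\mathcal A(X)$ for the norm closure of $\mathcal F(X)$. The space $X$ has the *approximation property* (AP) if its identity is a limit of finite rank operators uniformly on compact sets.

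Grothendieck [9] proved that $X$ has the AP if and only if, for every Banach space $Y$, every compact operator $Y\to X$ is a norm limit of finite rank operators. It has remained open whether it suffices to test $Y=X$.

> **Problem** ([13, Problem 1.e.9], [5, Problem 2.7]; see also [2]). If $\mathcal K(X)=\mathcal A(X)$, must $X$ have the AP?

### Previous results

Enflo [7] and Davie [6] found subspaces of $c_0$ and of $\ell_p$, $p>2$, without the AP. Alexander [1] and Bachelis [2] obtained subspaces of $\ell_p$ with $\mathcal K(X)\ne\mathcal A(X)$. The Problem has a positive answer for spaces with the compact approximation property, which is strictly weaker than the AP by Willis [20].

For two *different* spaces, all compact operators can be approximable without any AP assumption. This holds when the domain has type 2 and the target has cotype 2, by work of Kwapień, Maurey and John (see [10] and [19, Theorem 2.2]). For $X=Y$ that hypothesis forces $X$ to be isomorphic to a Hilbert space.

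The radical algebra $\mathfrak A_X=\mathcal K(X)/\mathcal A(X)$ was studied systematically by Tylli and Wirzenius [18, 19], following questions of Dales about its size and structure. They showed that it can contain $c_0$, be non-nilpotent, or have uncountably many closed ideals. They record the Problem as open in [18]. I know of no earlier space without the AP for which $\mathfrak A_X$ was shown to be finite-dimensional.

### New results

Throughout, $2<p\le\infty$. When $p=\infty$, the space $\ell_p$ and all $\ell_p$-sums are to be read as $c_0$ and $c_0$-sums.

**Theorem A.** *There is a closed subspace $X$ of $\ell_p$ which fails the AP and satisfies $\mathcal K(X)=\mathcal A(X)$. Moreover, the closure of $\mathcal F(X)$ for uniform convergence on compact sets has codimension exactly one in $\mathcal L(X)$.*

For $p<\infty$ this space is separable and uniformly convex.

**Theorem B.** *A finite-dimensional associative algebra $\mathfrak N$ is isomorphic to $\mathcal K(X)/\mathcal A(X)$ for some Banach space $X$ if and only if $\mathfrak N$ is nilpotent. In that case $X$ can be chosen to be a closed subspace of $\ell_p$.*

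In particular, $\mathcal A(X)$ can have any finite codimension in $\mathcal K(X)$.

### Method

The starting point is the idea of Lassalle and Turco [12], which builds on Carl–Stephani [4] and Sinha–Karn [15]. They measure the size of a compact set by an operator ideal norm. They also show that approximating the identity on a restricted class of compact sets amounts to approximating the operators that map the unit ball into that class.

We apply their measure of size, for the ideal of right 2-nuclear operators, to each block of a sequence space. This defines a class of *thin* sets. We then build a space with three properties.

1. It fails the AP (Section 4).
2. Its identity is approximable on thin compact sets (Section 5).
3. After subtraction of a block multiplier, every operator on it maps the unit ball to a thin set (Section 6).

The first step uses Enflo's differences of normalized traces. The third is in the spirit of the random spaces with few operators of Gluskin [8] and Szarek [17], and uses Kashin's splitting [11]. Haar-random blocks were recently used for other approximation problems by Cai and Sun [3]. Beyond standard facts, the only result we quote is concentration of measure on $SO(D)$.

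## 2. Notation and the size of a set

Let $q$ be the exponent conjugate to $p$, and put
$$\theta=\tfrac12-\tfrac1p=\tfrac1q-\tfrac12,\qquad \eta=\theta/8,\qquad \sigma=\eta/4 .$$
For $n\ge1$ put
$$M_n=n^{1+\eta},\qquad d_n=2\lceil \exp(n^{1/4})\rceil,\qquad D_n=d_n+d_{n+1},\qquad \mu_n=n^{1/8}d_n^{-1/2}.$$
Consecutive terms of each of these sequences are comparable. Also $d_{16n}$ is comparable to $d_n^2$, and $d_n$ grows faster than every power of $n$.

The notation $a\lesssim b$ means $a\le Cb$, where $C$ depends only on the fixed data of the construction unless we say otherwise. We write $n^{O(1)}$ for a quantity bounded by $Cn^C$, and $\operatorname{avg}$ for an arithmetic mean. We will use the inequality
$$\|t\|_p\le\|t\|_\infty^{2\theta}\,\|t\|_2^{1-2\theta}.\tag{2.1}$$

On coordinate spaces, $|\cdot|$ is the Euclidean norm and $\langle\cdot,\cdot\rangle$ is the standard *bilinear* pairing. We write $G^T$ for the transpose and $\|G\|_{HS}$ for the Hilbert–Schmidt norm.

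For a bounded subset $K$ of a finite-dimensional Euclidean space $F$, define
$$\mathfrak m(K)=\inf\{\|G\|_{HS}:\ G:\ell_2\to F,\ K\subset G(B_{\ell_2})\}.$$
This is the size $m_{\mathcal N^2}(K;F)$ of [12, Section 1]. Clearly $\mathfrak m(LK)\le\|L\|\,\mathfrak m(K)$ for linear maps $L$, and $\mathfrak m(B_F)\le\sqrt{\dim F}$.

**Lemma 2.1.**

(a) *If $(f_i)$ is orthonormal in $F$, then $\sum_i\sup_{w\in K}|\langle w,f_i\rangle|^2\le\mathfrak m(K)^2$.*

(b) *Let $G_j$ be countably many operators from Euclidean spaces into $F$, with $(\|G_j\|_{HS})_j\in\ell_q$. Then*
$$\mathfrak m\Big(\Big\{\sum_jG_j\xi_j:\ \|(|\xi_j|)_j\|_p\le1\Big\}\Big)\le\big\|(\|G_j\|_{HS})_j\big\|_q .$$

(c) *$\mathfrak m(K_1+K_2)\le\mathfrak m(K_1)+\mathfrak m(K_2)$.*

*Proof.* (a) If $K\subset G(B_{\ell_2})$, the $i$-th supremum is at most $|G^Tf_i|^2$.

(b) Put $\gamma_j=\|G_j\|_{HS}$. We may assume that $\gamma_j>0$ and $\sum\gamma_j^q=1$. Write
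$$G_j\xi_j=(\gamma_j^{q/2-1}G_j)(\gamma_j^{1-q/2}\xi_j).$$
The row operator $(\gamma_j^{q/2-1}G_j)_j$ has Hilbert–Schmidt norm 1. Hölder's inequality gives $\sum\gamma_j^{2-q}|\xi_j|^2\le1$.

(c) Apply (b) to two operators, with the exponents $(\infty,1)$. ∎

## 3. Random bases

Let $E_n=\mathbb K^{d_n}$, with standard basis $\mathcal E_n$. Regard the $E_n$ as mutually orthogonal, and let $P_n$ be the coordinate projection onto $E_n$. Put
$$F_n=E_n\oplus E_{n+1},\qquad R_n=P_n+P_{n+1}.$$

Choose Haar-distributed matrices $U_n,U_n'\in SO(D_n)$, all independent, and regard their columns as vectors in $F_n$. Let $V_n$ be the set of these $2D_n$ columns. We call them the *atoms of level $n$*. Almost surely all atoms are distinct. Since $V_n$ is a union of two orthonormal bases,
$$\sum_{z\in V_n}|\langle f,z\rangle|^2=2|R_nf|^2,\qquad \Big|\sum_{z\in V_n}a_zz\Big|^2\le2\sum_{z\in V_n}|a_z|^2.\tag{3.1}$$

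Put $H_n=E_1\oplus\dots\oplus E_{16n+1}$ and $W_n=V_1\cup\dots\cup V_{16n}$. Define $\Phi_n:\ell_2(W_n)\to H_n$ by $\Phi_na=\sum a_zz$. Then $\Phi_n\Phi_n^T=2\sum_{m\le16n}R_m$, so $\|\Phi_n\|\le2$.

Call a matrix $\Gamma:\mathbb K^{D_n}\to\ell_2(W_n)$ *sparse* if each column has at most $D_n^{1/4}$ nonzero entries. Let $\iota:F_n\to H_n$ be the inclusion. For $B:F_n\to H_n$ put
$$B^\circ=B-D_n^{-1}\operatorname{tr}(R_nB)\,\iota .$$
The map $B\mapsto B^\circ$ is the orthogonal projection onto $\iota^\perp$ for the Hilbert–Schmidt inner product $(\cdot,\cdot)_{HS}$.

**Proposition 3.1.** *Almost surely there is a constant $C$ such that the following hold.*

(i) *For all $k$, all atoms $z\ne z'$ and all $e\in\mathcal E_k$,*
$$|\langle P_kz,z'\rangle|\le C\mu_k,\qquad |\langle e,z\rangle|\le C\mu_k .$$
*If $z\in V_n$ and $k\in\{n,n+1\}$, then $|\langle P_kz,z\rangle-d_k/D_n|\le C\mu_k$.*

(ii) *For all $n$ and every operator $G$ from a Euclidean space into $F_n$,*
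$$\|G\|_{HS}\le C\sqrt{D_n}\ \operatorname*{avg}_{v\in V_n}|G^Tv| .$$

(iii) *For all $n$ and all sparse $\Gamma,\Gamma'$,*
$$\big|\big((\Phi_n\Gamma U_n^T)^\circ,(\Phi_n\Gamma'U_n'^{\,T})^\circ\big)_{HS}\big|\le C D_n^{3/4}\|\Gamma\|\,\|\Gamma'\| .$$

*Proof.* We use the following concentration inequality [14, Theorem 5.17]. Let $\psi$ be a real function of finitely many independent Haar matrices from special orthogonal groups of sizes at least $d$. If $\psi$ is $L$-Lipschitz for the $\ell_2$-sum of the Hilbert–Schmidt metrics, then
$$\mathbb P(|\psi-\mathbb E\psi|\ge t)\le2\exp\big(-(d-2)t^2/(24L^2)\big).\tag{3.2}$$
We also use that a Haar matrix $O\in SO(D)$, $D\ge3$, satisfies
$$\mathbb E\,O_{ab}=0,\qquad \mathbb E\,O_{ab}O_{a'b'}=\delta_{aa'}\delta_{bb'}/D.\tag{3.3}$$

Finitely many indices can be absorbed into $C$. By the Borel–Cantelli lemma, it therefore suffices to obtain summable failure probabilities. By taking real and imaginary parts we may assume $\mathbb K=\mathbb R$.

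(i) For a given $k$, only atoms of levels $k-1$ and $k$ matter, so there are $O(d_k^2)$ quantities to control. Each is 2-Lipschitz and has mean zero by (3.3). Since $\log d_k\lesssim k^{1/4}$, the assertion follows from (3.2) with $t=C\mu_k$ and $C$ large.

In the rest of the proof we omit the index $n$.

(ii) We recall Szarek's proof [16] of Kashin's theorem. The body $\Omega=\{f\in\mathbb R^D:\|f\|_1\le\sqrt D\}$ contains the Euclidean unit ball and has at most $3^D$ times its volume. Let $c=1/108$. By comparison of volumes, a maximal $c$-separated set of unit vectors in $c\Omega$ has at most $9^D$ elements.

The matrix $O=U'^{\,T}U$ is Haar distributed. For a fixed unit vector $f$, the volume bound gives $\mathbb P(Of\in2c\Omega)\le(6c)^D$. So with probability at least $1-2^{-D}$, no point of the separated set is mapped into $2c\Omega$. In that event no unit vector $f$ has both $f\in c\Omega$ and $Of\in c\Omega$. Consequently
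$$|f|\le (2/c)\sqrt D\ \operatorname*{avg}_{v\in V}|\langle f,v\rangle|\qquad(f\in F).$$
Apply this to each column of $G$ and use Minkowski's inequality in $\ell_2$.

(iii) Condition on all levels other than $n$, and fix $\Gamma,\Gamma'$ of norm at most 1. Put
$$B=\Phi\Gamma U^T,\qquad B'=\Phi\Gamma'U'^{\,T},\qquad \psi(U,U')=(B^\circ,B'^\circ)_{HS}.$$
Both $B$ and $B'$ have Hilbert–Schmidt norm at most $2\sqrt D$. Both are 3-Lipschitz functions of $(U,U')$, taking into account the dependence of $\Phi$ on $(U,U')$. Thus $\psi$ is $12\sqrt D$-Lipschitz.

To estimate its mean, separate the atoms of level $n$ from the others:
$$B=YU^T+U\Gamma_1U^T+U'\Gamma_2U^T,\qquad B'=Y'U'^{\,T}+U\Gamma_1'U'^{\,T}+U'\Gamma_2'U'^{\,T}.$$
Here $Y,Y'$ are fixed, and $\Gamma_i,\Gamma_i'$ are $D\times D$ contractions. Since $D$ is even, each of the sign changes $U\mapsto-U$ and $U'\mapsto-U'$ preserves the distribution. This kills seven of the nine terms of $\mathbb E\psi$ and leaves
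$$\mathbb E\big((U\Gamma_1U^T)^\circ,(U'\Gamma_2'U'^{\,T})^\circ\big)_{HS}+\mathbb E\big((U'\Gamma_2U^T)^\circ,(U\Gamma_1'U'^{\,T})^\circ\big)_{HS}.$$
The first term vanishes by independence, because $\mathbb E\,U\Gamma_1U^T$ is scalar. For the second, (3.3) gives
$$\mathbb E\,(U'\Gamma_2U^T,U\Gamma_1'U'^{\,T})_{HS}=\mathbb E\operatorname{tr}(\Gamma_2^TO\Gamma_1'O)=D^{-1}\operatorname{tr}(\Gamma_2\Gamma_1').$$
It also shows that the traces of $U'\Gamma_2U^T$ and $U\Gamma_1'U'^{\,T}$ have second moments at most 1. Hence $|\mathbb E\psi|\le1+1/D\le2$. By (3.2), for an absolute constant $c'>0$,
$$\mathbb P(|\psi|>2+D^{3/4})\le2\exp(-c'D^{3/2}).$$

For large $n$ we have $|W_n|\le D^3$. Put $s=\lfloor D^{1/4}\rfloor$. The sparse matrices then form a union of at most $D^{3sD}$ coordinate subspaces of dimension $sD$. In each subspace choose a $\frac14$-net of the operator norm unit ball, with at most $9^{sD}$ points.

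There are $\exp(O(D^{5/4}\log D))$ pairs of net points. So, with summable failure probability, $|\psi|\le2+D^{3/4}$ for all these pairs. Since $\psi$ is bilinear in $(\Gamma,\Gamma')$, its supremum over a pair of unit balls is at most twice its maximum over the corresponding nets. ∎

From now on we fix bases as in Proposition 3.1. By (i), distinct atoms $z\in V_m$ and $z'\in V_{m'}$ satisfy
$$|\langle z,z'\rangle|\lesssim\mu_m,\qquad\text{and}\qquad\langle z,z'\rangle=0\ \text{ if }|m-m'|>1.\tag{3.4}$$

## 4. The spaces and a matrix-valued trace

Fix $r\ge1$ and matrices $g_n\in GL_r(\mathbb K)$ satisfying
$$\|g_mg_n^{-1}\|\lesssim\max(m/n,\,n/m)^\sigma\qquad(m,n\ge1).\tag{4.1}$$
*For Theorem A one only needs $r=1$ and $g_n=1$. In that case all tensor factors and all subscripts on norms below can be ignored.*

An element $w\in E\otimes\mathbb K^r$ is an $r$-tuple $(w^1,\dots,w^r)$ of vectors of $E$. Matrices of size $r\times r$ act on the second factor, and $P_n,R_n$ act on the first. For $f\in E$ put $[w,f]=(\langle w^l,f\rangle)_{l\le r}\in\mathbb K^r$. For $w$ in $\mathbb K^r$ or in $E\otimes\mathbb K^r$, and for an $r\times r$ matrix $\Lambda$, put
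$$|w|_n=|g_nw|,\qquad |w|_n^*=|(g_n^T)^{-1}w|,\qquad \|\Lambda\|_n=\|g_n\Lambda g_n^{-1}\|.$$
By (4.1) we have $\|g_n^{\pm1}\|\lesssim n^\sigma$, and the norms with indices $n$ and $n+1$ are uniformly equivalent. We use these facts without comment.

For a sequence $x=(x_n)$ with $x_n\in E_n\otimes\mathbb K^r$, define
$$\nu_n(x)=\Big(|x_n|_n^p+M_n^p\sum_{z\in V_n}\big|[x,z]\big|_n^p\Big)^{1/p},$$
with a maximum if $p=\infty$. Here $[x,z]=[x_n+x_{n+1},z]$ for $z\in V_n$. Our space is
$$X=\{x:(\nu_n(x))_n\in\ell_p\},\qquad\|x\|=\|(\nu_n(x))_n\|_p .$$

The map
$$j:x\longmapsto\big((g_nx_n)_n,\ (M_ng_n[x,z])_{n,\,z\in V_n}\big)$$
is an isometry onto a closed subspace of an $\ell_p$-sum of finite-dimensional Euclidean spaces. Each Euclidean space embeds with distortion at most 2 in some $\ell_p^k$. Hence $X$ is isomorphic to a closed subspace of $\ell_p$.

The tail seminorms
$$t_N(x)=\|(\nu_n(x))_{n\ge N}\|_p$$
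tend to zero uniformly on relatively compact subsets of $X$. For $f\in F_n$ and $\xi\in\mathbb K^r$, the definition and (3.1) give
$$\|f\otimes\xi\|\lesssim\big(|f|+M_n\|(\langle f,z\rangle)_z\|_p\big)|\xi|_n\lesssim M_n|f|\,|\xi|_n,\tag{4.2}$$
where $z$ runs over all atoms.

### Multipliers

A sequence $L=(L_n)$ of $r\times r$ matrices acts on sequences by $Lx=(L_nx_n)$. For $z\in V_n$,
$$[Lx,z]=L_n[x,z]+(L_{n+1}-L_n)[x_{n+1},z].\tag{4.3}$$
By (3.1) it follows that
$$\nu_n(Lx)\lesssim\big(\|L_n\|_n+M_n\|L_{n+1}-L_n\|_n\big)\big(\nu_n(x)+\nu_{n+1}(x)\big).\tag{4.4}$$

Write $\widehat\Lambda$ for the constant multiplier $x\mapsto(\Lambda x_n)$. Consider the matrix algebra
$$\mathfrak N(g)=\{\Lambda:\ \|\Lambda\|_n\to0\}.$$
If $\Lambda\in\mathfrak N(g)$, then $\widehat\Lambda$ is a compact operator on $X$. Indeed, $j\widehat\Lambda$ is $j$ followed by a block diagonal operator whose blocks are finite-dimensional and have norms tending to zero.

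### The trace

For $T\in\mathcal L(X)$ define $r\times r$ matrices $\tau_n(T)$ by
$$\tau_n(T)\xi=\operatorname*{avg}_{e\in\mathcal E_n}\,[T(e\otimes\xi),e].$$

**Proposition 4.1.** *The limit $\tau(T)=\lim_n\tau_n(T)$ exists for every $T\in\mathcal L(X)$, and has the following properties.*

(a) *There is a nonincreasing sequence of numbers $\omega_n(T)\lesssim\|T\|$, tending to zero if $T$ is compact, such that*
$$\|\tau_n(T)\|_n+M_n\|\tau_{n+1}(T)-\tau_n(T)\|_n+n^\eta\|\tau(T)-\tau_n(T)\|_n\lesssim\omega_n(T).$$
*In particular, $\tau(T)\in\mathfrak N(g)$ if $T$ is compact.*

(b) *There is a compact set $K_0\subset X$ such that $\|\tau(T)\|\lesssim\sup_{x\in K_0}\|Tx\|$ for all $T$.*

(c) *$\tau$ vanishes on $\mathcal F(X)$, and $\tau(\widehat\Lambda)=\Lambda$ whenever $\widehat\Lambda\in\mathcal L(X)$.*

*Consequently $X$ fails the AP.*

*Proof.* For $v\in V_n$ put
$$\tilde v=\frac{D_n}{d_n}P_nv-\frac{D_n}{d_{n+1}}P_{n+1}v .$$
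By Proposition 3.1(i), $|\langle\tilde v,z\rangle|\lesssim\mu_n$ for every atom $z$. This includes $z=v$, where the two main terms cancel. The same bound holds with $e\in\mathcal E_n$ in place of $\tilde v$.

The sequence $M_n\mu_n^{2\theta}$ is bounded. So (2.1), (3.1) and (4.2) show that the compact sets
$$K_n=\big\{f\otimes\xi:\ f\in\mathcal E_n\cup\{\tilde v:v\in V_n\},\ |\xi|_n\le1\big\}\qquad(n\ge1)\tag{4.5}$$
are uniformly bounded in $X$. Put
$$\kappa_n=\sup_{x\in K_n}\nu_n(Tx),\qquad\omega_n(T)=\sup_{k\ge n}\kappa_k.$$
Then $\omega_n(T)\lesssim\|T\|$, and $\omega_n(T)\to0$ if $T$ is compact.

The trace of a bilinear form on $F_n$ is the same in every real orthonormal basis. Therefore
$$(\tau_n(T)-\tau_{n+1}(T))\xi=\operatorname*{avg}_{v\in V_n}\,[T(\tilde v\otimes\xi),v].$$
By the definition of $\nu_n$,
$$\|\tau_n(T)\|_n\le\kappa_n,\qquad\|\tau_{n+1}(T)-\tau_n(T)\|_n\le\kappa_n/M_n .$$
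For $k\ge n$ we have $\|\Lambda\|_n\lesssim(k/n)^{2\sigma}\|\Lambda\|_k$. Since $2\sigma<\eta$, the limit $\tau(T)$ exists and
$$\|\tau(T)-\tau_n(T)\|_n\lesssim n^{-2\sigma}\sum_{k\ge n}k^{2\sigma-1-\eta}\kappa_k\lesssim n^{-\eta}\omega_n(T).$$
This proves (a).

Taking $n=1$ and using $3\sigma<\eta$, we get $\|\tau(T)\|\lesssim\sup_kk^{-\sigma}\kappa_k$. So (b) holds with $K_0=\bigcup_{k\ge1}k^{-\sigma}K_k$, which contains $0$ and is compact.

Let $Tx=y(x)w$ have rank one. The $l$-th coordinate of $\tau_n(T)\xi$ is $d_n^{-1}y(w_n^l\otimes\xi)$. By (4.2) its modulus is at most $n^{O(1)}d_n^{-1}\|y\|\|w\||\xi|$, which tends to zero. Thus $\tau$ vanishes on $\mathcal F(X)$. The identity $\tau(\widehat\Lambda)=\Lambda$ is immediate.

Finally, for every $S\in\mathcal F(X)$,
$$1=\|\tau(I_X-S)\|\lesssim\sup_{x\in K_0}\|x-Sx\|.$$
So $X$ fails the AP. ∎

## 5. The identity is approximable on thin compact sets

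Call a bounded set $K\subset X$ **thin** if
$$\sup_n\ \frac{\mathfrak m(g_nP_nK)}{n^{\theta-1}\sqrt{d_n}}<\infty .$$

For $N\ge2$ let $\varphi=\varphi^{(N)}$ be the following cutoff sequence: $\varphi_n=1$ for $n\le N$, $\varphi_n=2-n/N$ for $N\le n\le2N$, and $\varphi_n=0$ for $n\ge2N$. By (4.3), multiplication by $\varphi$ can produce an error of order $M_N/N$, which is unbounded. On a thin set this error is large at few atoms, and we can correct it there.

**Proposition 5.1.** *If $K$ is thin, there are $S_N\in\mathcal F(X)$ and a constant $C_K$ such that*
$$\|x-S_Nx\|\le t_N(x)+C_KN^{-\eta}\qquad(x\in K,\ N\ge2).$$

*Proof.* In this proof constants may depend on $K$. Put $\varepsilon_n=n^{-1/p-1/4}$ and
$$I_n=\Big\{z\in V_n:\ \sup_{x\in K}\big|[x_{n+1},z]\big|_n>\varepsilon_n\Big\}.$$
Apply Lemma 2.1(a) to each of the two bases forming $V_n$, tensored with the standard basis of $\mathbb K^r$. This gives
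$$\varepsilon_n^2|I_n|\lesssim\mathfrak m(g_{n+1}P_{n+1}K)^2\lesssim n^{-1-2/p}d_n .$$
Thus $|I_n|\lesssim n^{-1/2}d_n$, and so
$$\mu_n|I_n|^{1/2}\lesssim n^{-1/8}.\tag{5.1}$$

Define bounded finite rank operators by
$$C_Nx=\sum_{n=N}^{2N-1}\sum_{z\in I_n}z\otimes[x_{n+1},z],\qquad S_Nx=(\varphi_nx_n)_n+\frac1N\,C_Nx .$$
Fix $x\in K$ and put $\rho_n=\nu_n(x)+\nu_{n+1}(x)+\nu_{n+2}(x)$, so that $\|\rho\|_p\lesssim1$. By (4.3), for $z\in V_n$,
$$[S_Nx,z]=\varphi_n[x,z]+\frac{w_z}{N},\qquad w_z=[C_Nx,z]-\mathbf 1_{\{N\le n<2N\}}[x_{n+1},z].$$
Note that $w_z=0$ unless $N-1\le n\le2N$. By (3.1),
$$|P_nC_Nx|_n\lesssim\rho_n,\qquad\Big(\sum_{z\in V_n}|w_z|_n^2\Big)^{1/2}\lesssim\rho_n.\tag{5.2}$$

Next we bound $\chi_n=\max_{z\in V_n}|w_z|_n$. Suppose $N\le n<2N$. If $z\in I_n$, the term of $C_Nx$ indexed by $z$ cancels $[x_{n+1},z]$ exactly. If $z\notin I_n$, then $|[x_{n+1},z]|_n\le\varepsilon_n$. For every $n$, all other contributions to $w_z$ come from atoms $z'\ne z$. So (3.4), the Cauchy–Schwarz inequality, (3.1) and (5.1) give
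$$\chi_n\lesssim\varepsilon_n+\mu_n\sum_{|k-n|\le1}\ \sum_{z'\in I_k}\big|[x_{k+1},z']\big|_k\lesssim\varepsilon_n+n^{-1/8}\rho_n .$$
Since $\chi$ is supported in $[N-1,2N]$, we obtain $\|\chi\|_p\lesssim N^{-1/4}+N^{-1/8}\lesssim N^{-1/8}$.

By (2.1), (5.2) and Hölder's inequality,
$$\big\|(|w_z|_n)_{n,\,z\in V_n}\big\|_p\lesssim\big\|(\chi_n^{2\theta}\rho_n^{1-2\theta})_n\big\|_p\le\|\chi\|_p^{2\theta}\|\rho\|_p^{1-2\theta}\lesssim N^{-\theta/4}=N^{-2\eta}.$$
The triangle inequality in the ambient $\ell_p$-sum now yields
$$\|x-S_Nx\|\le t_N(x)+\frac{C}{N}\big(1+M_{2N}N^{-2\eta}\big)\le t_N(x)+C_KN^{-\eta}.\qquad∎$$

## 6. Operators have thin images, up to multipliers

### Sparse expansions of functionals

For $y\in X^*$ and an atom $z$, define $y[z]\in\mathbb K^r$ by $\langle\xi,y[z]\rangle=y(z\otimes\xi)$. For a sequence $h=(h_m)$ with $h_m\in E_m\otimes\mathbb K^r$, put
$$\|h\|_*=\|(|h_m|_m^*)_m\|_q,\qquad\langle x,h\rangle=\sum_m\langle x_m,h_m\rangle .$$
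For a family $a=(a_z)$ of vectors of $\mathbb K^r$ indexed by the atoms, put
$$\|a\|_{\rm I}=\Big(\sum_m\sum_{z\in V_m}\big(|a_z|_m^*/M_m\big)^q\Big)^{1/q},\qquad
\|a\|_{\rm II}=\Big(\sum_m\Big(\sum_{z\in V_m}(|a_z|_m^*)^2\Big)^{q/2}\Big)^{1/q}.$$
If either norm is finite, then $\sum_z\langle[x,z],a_z\rangle$ converges absolutely for every $x\in X$. By (3.1),
$$\Big\|\sum_zz\otimes a_z\Big\|_*\lesssim\|a\|_{\rm II}.\tag{6.1}$$
Let $s_m=\lceil M_m^{1/\theta}\rceil$, and note that $s_m=m^{O(1)}$.

**Lemma 6.1.** *For each $y\in B_{X^*}$ there is a set $J(y)$ of atoms, with $|J(y)\cap V_m|\le s_m$ for all $m$, which has the following property. Let $J\supset J(y)$ satisfy $|J\cap V_m|\lesssim s_m\sqrt{d_m}$ for all $m$. Then there are families $a,b$ supported on $J$, and a sequence $h$, such that*
$$\|a\|_{\rm I}+\|b\|_{\rm II}+\|h\|_*\lesssim1,\qquad y[z]=a_z+b_z\quad(z\in J),$$
*and*
$$y(x)=\langle x,h\rangle+\sum_{z\in J}\big\langle[x,z],y[z]\big\rangle\qquad(x\in X).$$

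*Proof.* Apply the Hahn–Banach theorem to the embedding $j$. It gives
$$y(x)=\langle x,h'\rangle+\sum_z\langle[x,z],a_z'\rangle,\qquad\|h'\|_*\le1,\quad\|a'\|_{\rm I}\le1 .$$
At level $m$, let $J(y)$ consist of the $s_m$ atoms with the largest values of $|a_z'|_m^*$, or of all atoms if there are fewer than $s_m$. Let $a$ be the restriction of $a'$ to $J(y)$.

If the $s$ largest entries of a scalar sequence $c$ are removed, the remaining entries have modulus at most $s^{-1/q}\|c\|_q$. Their $\ell_2$-norm is therefore at most $s^{-\theta}\|c\|_q$ (Stechkin's inequality). Since $s_m^{-\theta}M_m\le1$, we get $\|a'-a\|_{\rm II}\le1$. By (6.1), the discarded terms can be absorbed into $h'$:
$$y(x)=\langle x,h''\rangle+\sum_{z\in J(y)}\langle[x,z],a_z\rangle,\qquad\|h''\|_*\lesssim1 .$$

For $z\in J\cap V_m$ it follows that $y[z]=a_z+b_z$, where
$$b_z=[h'',z]+\sum_{z'\in J(y)\setminus\{z\}}\langle z,z'\rangle a_{z'} .$$
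By (3.1), the first terms form a family of $\|\cdot\|_{\rm II}$-norm $\lesssim1$. By (3.4), the second term has $|\cdot|_m^*$-norm $\lesssim\mu_ms_mM_m$. The $\ell_2$-norm of these numbers over $z\in J\cap V_m$ is thus at most $m^{O(1)}d_m^{-1/4}$, which is summable in $m$. Hence $\|b\|_{\rm II}\lesssim1$.

Finally, take $h=h''-\sum_{z\in J}z\otimes b_z$ and use (6.1). ∎

### The main estimate

**Proposition 6.2.** *Let $A:X\to F_n$ be linear, and suppose that*
$$|Ax|\le M_n\|x\|,\qquad|\langle Ax,v\rangle|\le\|x\|\qquad(x\in X,\ v\in V_n).$$
*Then there are scalars $\lambda_1,\dots,\lambda_r$ such that*
$$\mathfrak m\Big(\Big\{Ax-\sum_{l=1}^r\lambda_lR_nx^l:\ x\in B_X\Big\}\Big)\lesssim n^{\theta+2\sigma}\sqrt{D_n}.$$

*Proof.* Write $D=D_n$. We may assume that $n$ is large, since for bounded $n$ we can take all $\lambda_l=0$.

For $v\in V_n$ let $y_v(x)=\langle Ax,v\rangle$, so that $y_v\in B_{X^*}$. Put
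$$J_v=J(y_v)\cap W_n,\qquad J_\infty=\bigcup_{v\in V_n}J(y_v)\setminus W_n .$$
For $m>16n$ we have $|J_\infty\cap V_m|\le2Ds_m\lesssim s_m\sqrt{d_m}$. So Lemma 6.1 applies to $y_v$ with $J=J_v\cup J_\infty$, with constants independent of $n$ and $v$. Call the resulting objects $a^v,b^v,h^v$.

Since $J_\infty$ does not depend on $v$, we can define a linear map $A_1:X\to F_n$ by
$$A_1x=\sum_{z\in J_\infty}A(z\otimes[x,z]).$$
The series converges, because it converges absolutely after pairing with each $v\in V_n$. Lemma 6.1 gives
$$\langle(A-A_1)x,v\rangle=\langle x,h^v\rangle+\sum_{z\in J_v}\big\langle[x,z],y_v[z]\big\rangle\qquad(v\in V_n).\tag{6.2}$$
Let $Q=P_1+\dots+P_{16n+1}$, and put
$$A_2=(A-A_1)(I_X-Q),\qquad A_3=(A-A_1)Q .$$
Then $A=A_1+A_2+A_3$. We treat the three terms in turn.

**Step 1: $\mathfrak m(A_1B_X)\lesssim\sqrt D$.**

For $z\in J_\infty\cap V_m$ define $G_z:\mathbb K^r\to F_n$ by $G_z\xi=A(z\otimes g_m^{-1}\xi)$. Then $|G_z^Tv|=|y_v[z]|_m^*$. By Proposition 3.1(ii),
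$$\|G_z\|_{HS}\lesssim\sqrt D\,(\alpha_z+\beta_z),\qquad\alpha_z=\operatorname*{avg}_{v\in V_n}|a_z^v|_m^*,\quad\beta_z=\operatorname*{avg}_{v\in V_n}|b_z^v|_m^* .$$
Write $G_z=G_z'+G_z''$, where $G_z'$ and $G_z''$ are scalar multiples of $G_z$ with $\|G_z'\|_{HS}\lesssim\sqrt D\alpha_z$ and $\|G_z''\|_{HS}\lesssim\sqrt D\beta_z$. Minkowski's inequality gives
$$\sum_m\sum_{z\in J_\infty\cap V_m}(\alpha_z/M_m)^q\lesssim1,\qquad\sum_m\Big(\sum_{z\in J_\infty\cap V_m}\beta_z^2\Big)^{q/2}\lesssim1.\tag{6.3}$$
Now
$$A_1x=\sum_m\sum_{z\in J_\infty\cap V_m}\frac{G_z'}{M_m}\big(M_mg_m[x,z]\big)+\sum_m\Big(\sum_{z\in J_\infty\cap V_m}G_z''\,g_m[x,z]\Big).$$
Apply Lemma 2.1(b) to the first sum, with one operator for each atom. Apply it to the second sum with one operator for each level $m$. The input at level $m$ is the vector $(g_m[x,z])_{z\in J_\infty\cap V_m}$, whose Euclidean norm is $\lesssim\nu_m(x)+\nu_{m+1}(x)$ by (3.1). The claim follows from (6.3) and Lemma 2.1(c).

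**Step 2: $\mathfrak m(A_2B_X)\lesssim\sqrt D$.**

All atoms in $W_n$ lie in $H_n$. So (6.2) gives
$$\langle A_2x,v\rangle=\sum_{m>16n+1}\langle x_m,h_m^v\rangle .$$
For $m>16n+1$ and $w\in E_m\otimes\mathbb K^r$, put $G_mw=A_2(g_m^{-1}w)$. Then $A_2x=\sum_{m>16n+1}G_mg_mx_m$ and $|G_m^Tv|=|h_m^v|_m^*$. Proposition 3.1(ii) and Minkowski's inequality give
$$\big\|(\|G_m\|_{HS})_m\big\|_q\lesssim\sqrt D\ \operatorname*{avg}_{v\in V_n}\|h^v\|_*\lesssim\sqrt D .$$
The claim follows from Lemma 2.1(b).

**Step 3: $A_3$ is nearly scalar.**

Write $A_3x=\sum_lS_l^TQx^l$, with operators $S_l:F_n\to H_n$. Fix $l$, and let $\mathbf e_l$ be the $l$-th basis vector of $\mathbb K^r$. By (6.2),
$$S_lv=Q(h^v)^l+\sum_{z\in J_v}\langle A(z\otimes\mathbf e_l),v\rangle\,z\qquad(v\in V_n).\tag{6.4}$$
Since $q\le2$, we have $|Qh^v|\lesssim n^\sigma$.

Let $u_1,\dots,u_D$ be the columns of $U_n$. Define a matrix $\Gamma$ by
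$$\Gamma_{z,i}=\mathbf 1_{\{z\in J_{u_i}\}}\,\langle A(z\otimes\mathbf e_l),u_i\rangle\qquad(z\in W_n,\ 1\le i\le D).$$
Each column has at most $s=\sum_{m\le16n}s_m=n^{O(1)}$ nonzero entries. So $\Gamma$ is sparse for large $n$.

The Euclidean norm of row $z$ is at most $|A(z\otimes\mathbf e_l)|$. By the first hypothesis on $A$ and (4.2), all row norms are bounded by some $\varrho=n^{O(1)}$. Applying the Cauchy–Schwarz inequality in each row gives
$$|\Gamma c|^2\le\varrho^2\sum_z\ \sum_{i:\,z\in J_{u_i}}|c_i|^2\le\varrho^2s\,|c|^2\qquad(c\in\mathbb K^D).$$
Thus $\|\Gamma\|=n^{O(1)}$. Define $\Gamma'$ in the same way from the columns of $U_n'$.

Put $B=\Phi_n\Gamma U_n^T$ and $B'=\Phi_n\Gamma'U_n'^{\,T}$. By (6.4),
$$\|S_l-B\|_{HS}+\|S_l-B'\|_{HS}\lesssim n^\sigma\sqrt D .$$
Proposition 3.1(iii) now gives
$$\|B^\circ\|_{HS}^2\le\|B^\circ-B'^\circ\|_{HS}^2+2\,|(B^\circ,B'^\circ)_{HS}|\lesssim n^{2\sigma}D+n^{O(1)}D^{3/4}\lesssim n^{2\sigma}D .$$
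Hence $\lambda_l=D^{-1}\operatorname{tr}(R_nB)$ satisfies $\|S_l-\lambda_l\iota\|_{HS}\lesssim n^\sigma\sqrt D$.

Finally,
$$A_3x-\sum_l\lambda_lR_nx^l=\sum_l(S_l-\lambda_l\iota)^TQx^l,$$
and Hölder's inequality gives $|Qx|\lesssim n^{\theta+\sigma}\|x\|$. So the image of $B_X$ under this map has size $\lesssim n^{\theta+2\sigma}\sqrt D$. Combining the three steps by Lemma 2.1(c) completes the proof. ∎

**Corollary 6.3.** *For every $T\in\mathcal L(X)$ and every $n$,*
$$\mathfrak m\big(g_n(P_nT-\tau_n(T)P_n)B_X\big)\lesssim n^{\theta-1}\sqrt{d_n}\,\|T\|.$$

*Proof.* Assume $\|T\|\le1$. For a small fixed $c>0$, each of the $r$ components of $cM_ng_nR_nT$ satisfies the hypotheses of Proposition 6.2. Apply that proposition to each component, project by $P_n$, and use $2\sigma\le\eta$. We obtain an $r\times r$ matrix $\Lambda$ such that
$$K=g_n(P_nT-\Lambda P_n)B_X\qquad\text{satisfies}\qquad\mathfrak m(K)\lesssim n^{\theta-1}\sqrt{d_n}.$$

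It remains to replace $\Lambda$ by $\tau_n(T)$. Let $|\xi|_n\le1$. Then
$$g_n(\tau_n(T)-\Lambda)\xi=\operatorname*{avg}_{e\in\mathcal E_n}\big[g_n(P_nT-\Lambda P_n)(e\otimes\xi),e\big].$$
The vectors $e\otimes\xi$ belong to the uniformly bounded sets (4.5). By Lemma 2.1(a) and the Cauchy–Schwarz inequality,
$$\|\tau_n(T)-\Lambda\|_n\lesssim\mathfrak m(K)/\sqrt{d_n}\lesssim n^{\theta-1}.$$
So $g_n(\tau_n(T)-\Lambda)P_nB_X$ lies in a Euclidean ball of radius $\lesssim n^{\theta-1}$ and dimension $rd_n$. Lemma 2.1(c) finishes the proof. ∎

## 7. Proofs of the main theorems

**Theorem 7.1.** *Let $(g_n)$ satisfy (4.1), and let $X$ be the space of Section 4.*

(a) *The closure of $\mathcal F(X)$ in $\mathcal L(X)$ for uniform convergence on compact sets is $\ker\tau$.*

(b) *$\mathcal K(X)=\mathcal A(X)\oplus\{\widehat\Lambda:\Lambda\in\mathfrak N(g)\}$. In particular, the algebra $\mathcal K(X)/\mathcal A(X)$ is isomorphic to $\mathfrak N(g)$.*

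*Proof.* By Proposition 4.1(b) and (c), $\tau$ vanishes on the closure in (a), and hence on $\mathcal A(X)$.

Conversely, suppose that $\tau(T)=0$. Put $L_n=\tau_n(T)$ and $\omega_n=\omega_n(T)$. Proposition 4.1(a) gives
$$\|L_n\|_n\lesssim n^{-\eta}\omega_n,\qquad M_n\|L_{n+1}-L_n\|_n\lesssim\omega_n .$$
By (4.4), the multiplier $L=(L_n)$ is a bounded operator on $X$.

Let $L^{(N)}$ be the finite rank multiplier $(\varphi_nL_n)$, with $\varphi=\varphi^{(N)}$ as in Section 5. The sequence $((1-\varphi_n)L_n)$ vanishes for $n\le N$. Its successive differences are
$$(1-\varphi_{n+1})(L_{n+1}-L_n)+N^{-1}\mathbf 1_{\{N\le n<2N\}}L_n .$$
For $n<2N$ we have $M_nn^{-\eta}/N\le2$. So (4.4) gives
$$\|(L-L^{(N)})x\|\lesssim\omega_N\,t_N(x).\tag{7.1}$$

By Corollary 6.3, the set $(T-L)B_X$ is thin. Let $S_N$ be the operators given by Proposition 5.1 for this set, and put
$$T_N=L^{(N)}+S_N(T-L)\in\mathcal F(X).$$
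There is a constant $C_T$ such that, for all $x\in B_X$ and $N\ge2$,
$$\|Tx-T_Nx\|\le C_T\big(\omega_Nt_N(x)+t_N((T-L)x)+N^{-\eta}\big).\tag{7.2}$$
The right side tends to zero uniformly on compact subsets of $B_X$. This proves (a).

Now suppose in addition that $T$ is compact. Then $\omega_N\to0$, so $L\in\mathcal A(X)$ by (7.1). Thus $T-L$ is compact, and the right side of (7.2) tends to zero uniformly on all of $B_X$. We have shown that
$$\mathcal K(X)\cap\ker\tau=\mathcal A(X).$$

For an arbitrary compact $T$, the matrix $\Lambda=\tau(T)$ belongs to $\mathfrak N(g)$ by Proposition 4.1(a). So $\widehat\Lambda$ is compact, and $T-\widehat\Lambda\in\mathcal K(X)\cap\ker\tau=\mathcal A(X)$. The sum in (b) is direct because $\tau(\widehat\Lambda)=\Lambda$. Since $\Lambda\mapsto\widehat\Lambda$ is multiplicative, (b) follows. ∎

### Proof of Theorem A

Take $r=1$ and $g_n=1$. The space $X$ is isomorphic to a closed subspace of $\ell_p$, and it fails the AP by Proposition 4.1. Here $\mathfrak N(g)=\{0\}$, so $\mathcal K(X)=\mathcal A(X)$ by Theorem 7.1(b). Since $\tau$ is a nonzero scalar functional, Theorem 7.1(a) gives the assertion about codimension. ∎

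### Proof of Theorem B

*Necessity.* This direction is well known. A finite-dimensional algebra which is not nilpotent contains a nonzero idempotent. But if $T$ is compact and $(I-T)T\in\mathcal A(X)$, then $T\in\mathcal A(X)$, because $I-T$ is invertible modulo finite rank operators. So $\mathcal K(X)/\mathcal A(X)$ has no nonzero idempotent.

*Sufficiency.* Let $\mathfrak N$ be nilpotent. By Theorem 7.1, it suffices to find $(g_n)$ satisfying (4.1) with $\mathfrak N(g)\cong\mathfrak N$.

Let $\mathfrak N^+=\mathbb K1\oplus\mathfrak N$ be the unitization, and let $r=\dim\mathfrak N^+$. Identify $\mathfrak N^+$ with $\mathbb K^r$ by a basis adapted to the filtration
$$\mathfrak N^0:=\mathfrak N^+\supset\mathfrak N\supset\mathfrak N^2\supset\dots\supset\mathfrak N^r=\{0\}.$$
For $t\ge1$, let $\delta_t$ be the diagonal matrix which multiplies the basis vectors in $\mathfrak N^i\setminus\mathfrak N^{i+1}$ by $t^{-i}$.

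For $a,b\in\mathfrak N$, let $\mathsf L_a$ and $\mathsf R_b$ be left and right multiplication on $\mathfrak N^+$. These operators commute with each other and are nilpotent. Since $\mathsf L_a$ maps $\mathfrak N^i$ into $\mathfrak N^{i+1}$,
$$\|\delta_t\mathsf L_a\delta_t^{-1}\|=O(1/t).\tag{7.3}$$

Define a continuous path $\gamma:[1,\infty)\to GL_r(\mathbb K)$ as follows. On $[k,k+1]$ it starts at $\delta_k$. For each $b$ in a fixed basis of $\mathfrak N$ in turn, it runs along $\delta_k(I+s\mathsf R_b)$ from $s=0$ to $s=k^{r+1}$ and back. It then runs along $\delta_t$ from $t=k$ to $t=k+1$.

We claim that
$$\{\Lambda:\ \gamma(t)\Lambda\gamma(t)^{-1}\to0\ \text{ as }t\to\infty\}=\{\mathsf L_a:a\in\mathfrak N\}.\tag{7.4}$$
The inclusion $\supset$ follows from (7.3), because $\mathsf L_a$ commutes with every $\mathsf R_b$.

Conversely, let $\Lambda$ belong to the left side, and let $b$ be one of the basis elements. Since $\mathsf R_b$ is nilpotent,
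$$\pi(s)=(I+s\mathsf R_b)\Lambda(I+s\mathsf R_b)^{-1}$$
is a polynomial in $s$. As $\|\delta_k\|\|\delta_k^{-1}\|\le k^r$, we have $\|\pi(k^{r+1})\|=O(k^r)$. So $\pi$ is constant, and $\pi'(0)=0$ says that $\Lambda$ commutes with $\mathsf R_b$.

It follows that $\Lambda(b)=\Lambda(1)b$ for all $b\in\mathfrak N^+$. Hence $\Lambda=\alpha I+\mathsf L_a$ for some $\alpha\in\mathbb K$ and $a\in\mathfrak N$. The conjugates of $\Lambda$ along $\gamma$ then tend to $\alpha I$, so $\alpha=0$. This proves (7.4).

By continuity, choose $1=t_0<t_1<\cdots$ with $t_i\to\infty$ such that
$$\|\gamma(t)\gamma(t')^{-1}\|\le2^\sigma\qquad(t,t'\in[t_i,t_{i+1}]).$$
Put $g_n=\gamma(t_i)$ for $2^i\le n<2^{i+1}$. Then
$$\|g_mg_n^{-1}\|\le\big(2\max(m/n,\,n/m)\big)^\sigma,$$
so (4.1) holds. By the choice of the $t_i$, we have $g_n\Lambda g_n^{-1}\to0$ if and only if $\gamma(t)\Lambda\gamma(t)^{-1}\to0$. So (7.4) gives $\mathfrak N(g)=\{\mathsf L_a:a\in\mathfrak N\}\cong\mathfrak N$. ∎
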